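\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\g}{\mathfrak g}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fu}{\mathfrak u}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\IM}{\mathrm{Im}\,}
\newcommand{\RE}{\mathrm{Re}\,}

\title[Quasi-homogeneous hyperbolic manifolds]{Siegel realizations and K\"ahler potentials\\ of quasi-homogeneous hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every Kobayashi hyperbolic manifold with a cocompact automorphism group is a Siegel domain of the third kind. Its base is the product of a bounded symmetric domain and a manifold on which the group acts discretely.

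As an application, a K\"ahler manifold with a potential that is invariant up to constants under a cocompact group is a Siegel domain of the second kind. In particular, suppose that a domain in $\CC^n$ is biholomorphic to a bounded domain and has a cocompact affine automorphism group. Then a polynomial automorphism of $\CC^n$ maps it onto a Siegel domain, and its canonical K\"ahler--Einstein potential has constant differential norm.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
Let $M$ be a connected complex manifold. A subgroup $G\subset\Aut(M)$ is \emph{cocompact} if $M=GM_0$ for a compact set $M_0$, and $M$ is \emph{quasi-homogeneous} if $\Aut(M)$ is cocompact. A potential $\varphi$ of a K\"ahler form $\omega=\sqrt{-1}\partial\bar\partial\varphi$ is \emph{quasi-invariant} under $G$ if $\varphi\circ g-\varphi$ is constant for each $g\in G$. It has \emph{constant differential norm} if $\|\partial\varphi\|_\omega$ is constant.

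Vinberg--Gindikin--Pyatetskii-Shapiro \cite{VGP} proved that a bounded homogeneous domain is biholomorphic to an affine homogeneous Siegel domain of the second kind. Nakajima \cite{Nak} extended this to homogeneous Kobayashi hyperbolic manifolds. From this realization, Kai--Ohsawa \cite{KO} obtained a potential of the Bergman metric with constant differential norm. Choi--Lee--Yoo \cite{CLY} and Lee--Seo \cite{LS} then studied, for the disc and the ball, how the Siegel realization can be recognized from such a potential or from affine symmetries.

The opposite kind of quasi-homogeneity occurs when $M$ covers a compact manifold. Here Vey \cite{Vey} proved that a generalized Siegel domain must be symmetric, and Frankel \cite{Fr89} proved the same for convex domains. By Nadel \cite{Nad} and Frankel \cite{Fr95}, the universal cover of a compact manifold with ample canonical bundle is the product of a bounded symmetric domain and a manifold with discrete automorphism group.

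Many quasi-homogeneous manifolds belong to neither class. One example is the tube over a nonhomogeneous cone of Kac--Vinberg \cite{KV}, and further examples can be built from families of abelian varieties (Remark~\ref{examples}). The homogeneous theory starts from an algebraic model of $M$, and the theory of compact quotients uses a lattice. Neither is available in general.

\medskip

In this paper we determine the structure of all quasi-homogeneous hyperbolic manifolds. No K\"ahler metric, convexity, boundary regularity or simple connectivity is assumed. A Siegel domain of the third kind over $B$ is a holomorphic family, parametrized by $B$, of Siegel domains of the second kind with a fixed cone. Section~\ref{third} gives the precise definition, together with those of its translations and linear automorphisms.

\begin{theorem}\label{main1}
Let $M$ be a connected Kobayashi hyperbolic manifold and let $G\subset\Aut(M)$ be a closed cocompact subgroup. Then $M$ can be identified with a Siegel domain of the third kind over a hyperbolic manifold $B$, in such a way that the following hold.
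\begin{enumerate}
\item $G=U\rtimes L$, where $U$ is the group of all translations and $L$ consists of linear automorphisms.
\item $B=D\times B'$, where $D$ is a bounded symmetric domain. The group $L$ acts on each factor separately, and its image in $\Aut(B')$ is discrete and cocompact.
\end{enumerate}
The fibers, $D$ and $B'$ may be points. If $G$ is unimodular, then $M=D\times B'$.
\end{theorem}

Thus a quasi-homogeneous bounded domain is assembled from a convex cone, a Heisenberg-type group, a symmetric domain and a covering of a compact orbifold. To our knowledge, no such description was known for general cocompact groups. A potential detects when the base disappears.

\begin{theorem}\label{main2}
Let $M$ be a connected complex manifold of positive dimension and let $G\subset\Aut(M)$ be cocompact. The following are equivalent.
\begin{enumerate}
\item Some K\"ahler form on $M$ has a potential that is quasi-invariant under $G$.
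\item There is a biholomorphism from $M$ onto a Siegel domain of the second kind under which $G$ acts by affine maps.
\end{enumerate}
\end{theorem}

This lets us treat the affine problem of \cite{LS} without prescribing the biholomorphism type and without transitivity. It also extends the theorem of Kai--Ohsawa beyond homogeneous domains.

\begin{theorem}\label{main3}
Let $\Omega\subset\CC^n$ be a domain biholomorphic to a bounded domain. Suppose that its group of affine automorphisms is cocompact. Then a polynomial automorphism of $\CC^n$ maps $\Omega$ onto a Siegel domain of the second kind. If $k$ is the dimension of its cone, then
$$
\|\partial\log K_\Omega\|^2\equiv n+k\quad\text{and}\quad\|\partial\log\det(g_{i\bar j})\|^2\equiv n+k.
$$
Here $K_\Omega$ is the Bergman kernel on the diagonal, $(g_{i\bar j})$ is the complete K\"ahler--Einstein metric with Ricci curvature $-1$, and each norm is taken in the corresponding metric.
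\end{theorem}

The polynomial automorphism cannot always be chosen affine, even for the ball (Remark~\ref{notaffine}).

The proof of Theorem~\ref{main1} studies how long a complete holomorphic vector field can be integrated in imaginary time. This produces a convex cone in the nilradical of $G$ and a dilation flow on $M$ commuting with $G$. At first the flow is only known to be continuous. Its recurrence modulo $G$ yields a holomorphic retraction onto the base, and its contracted directions turn out to be the orbits of $U$.

Several ingredients have earlier sources. We rescale by a cocompact group as in \cite{Fr89}. The plurisuperharmonicity of imaginary lifetimes is familiar for Stein manifolds \cite{For}, and limit retractions come from the iteration theory of Bedford \cite{Bed} and Abate \cite{Ab}. Contraction subgroups and nonunimodularity play related roles in \cite{CCMT} for Gromov hyperbolic spaces and in \cite{BL} for Einstein manifolds.

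\medskip

Section~\ref{siegel} describes the model domains. Section~\ref{fields} constructs the cone, and Section~\ref{fibration} constructs the Siegel fibration. In Section~\ref{proof1} we analyze its base and prove Theorem~\ref{main1}. Theorems~\ref{main2} and~\ref{main3} are proved in Section~\ref{proof23}.

\section{Geometry of Siegel domains}\label{siegel}

\subsection{Siegel domains of the third kind}\label{third}
We use a real form of the construction in \cite{PS,Sat}. The data are:
\begin{itemize}
\item a connected complex manifold $B$;
\item real vector spaces $\fa$ and $W$, of dimensions $k$ and $2m$;
\item an open convex cone $C\subset\fa$ containing no line;
\item an alternating bilinear map $\sigma\colon W\times W\to\fa$;
\item complex structures $J_b$ on $W$, whose $(-\sqrt{-1})$-eigenspaces in $W_\CC$ depend holomorphically on $b\in B$.
\end{itemize}
We require
\begin{equation}\label{positive}
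\sigma(J_bu,J_bv)=\sigma(u,v),\qquad \sigma(u,J_bu)\in\overline C\setminus\{0\}\quad(u\ne0).
\end{equation}
The associated \emph{Siegel domain of the third kind} is $\mathcal D=B\times W\times\fa\times C$, with coordinates $(b,u,x,y)$. Its $(1,0)$-forms are spanned by those of $B$, the $J_b$-linear forms in $du$, and the components of
\begin{equation}\label{theta}
\theta+\sqrt{-1}\,dy,\qquad\text{where }\ \theta=dx+\tfrac12\sigma(u,du).
\end{equation}
We allow $\fa=W=0$, in which case $\mathcal D=B$.

Let $H_b(u)=\frac14\sigma(u,J_bu)$ and $w=x+\sqrt{-1}(y+H_b(u))$. For fixed $b$, the form $dw$ differs from $\theta+\sqrt{-1}dy$ by a $J_b$-linear form in $du$. Hence the fiber over $b$ is the \emph{Siegel domain of the second kind}
\begin{equation}\label{second}
\{(w,u)\in\fa_\CC\times(W,J_b):\ \IM w-H_b(u)\in C\}.
\end{equation}
Tubes over cones, for which $W=0$, are included.

The \emph{translations} of $\mathcal D$ are the maps
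$$
(b,u,x,y)\mapsto\big(b,\ u+u_0,\ x+x_0-\tfrac12\sigma(u_0,u),\ y\big).
$$
A \emph{linear automorphism} is an automorphism of the form
$$
(b,u,x,y)\mapsto(l_Bb,\ l_Wu,\ l_\fa x,\ l_\fa y).
$$
Here $l_B\in\Aut(B)$, $l_W\in GL(W)$, $l_\fa$ belongs to the linear automorphism group $\Aut(C)$, and $\sigma(l_Wu,l_Wv)=l_\fa\sigma(u,v)$. When $B$ is a point, both kinds of maps are complex affine in the coordinates of \eqref{second}.

We write $C^*$ for the open dual cone. Its characteristic function $\kappa(y)=\int_{C^*}e^{-\xi(y)}d\xi$ on $C$ satisfies $\kappa(ly)=|\det l|^{-1}\kappa(y)$ for $l\in\Aut(C)$. The Hessian of $\log\kappa$ is an invariant Riemannian metric, and $\Aut(C)$ acts properly on $C$.

\begin{remark}\label{examples}
Take a holomorphic family of polarized abelian varieties over a compact hyperbolic manifold $X$. Let $B$ be the universal cover of $X$, let $W$ be the first real homology of a fiber, let $\sigma$ be the polarization, and let $C=\R_{>0}$. Then $\mathcal D$ is hyperbolic. The translations, the dilations and $\pi_1(X)$ generate a cocompact group of automorphisms. So the fibers in Theorem~\ref{main1} can vary with an arbitrary period map of this kind.
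\end{remark}

\subsection{Canonical potentials}
\begin{lemma}\label{norm}
On an $n$-dimensional Siegel domain \eqref{second}, the potentials $\log K$ and $\log\det(g_{i\bar j})$ satisfy $\|\partial\varphi\|^2\equiv n+k$.
\end{lemma}
\begin{proof}
Translations have Jacobian one, so $\varphi=f(y)$. The dilation $(w,u)\mapsto(\lambda w,\lambda^{1/2}u)$ gives $f(\lambda y)=f(y)-(n+k)\log\lambda$. Thus $\sum f_ay_a=-(n+k)$ and $\sum_b f_{ab}y_b=-f_a$. In
$$
\partial\bar\partial\varphi=\sum f_{ab}\,\partial y_a\wedge\bar\partial y_b+\sum f_a\,\partial\bar\partial y_a,
$$
the second sum involves only $du$ and $d\bar u$. Therefore $\|\partial\varphi\|^2=\sum f^{ab}f_af_b=n+k$.
\end{proof}

\subsection{Invariant vector fields with positive divergence}
\begin{lemma}\label{div}
Let a unimodular Lie group $\Gamma$ act properly and cocompactly on a manifold, preserving a smooth positive density $\nu$ and a vector field $V$. Then $\mathrm{div}_\nu V$ is not everywhere positive.
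\end{lemma}
\begin{proof}
Choose a smooth $\chi\ge0$ with compact support such that $\int_\Gamma\chi(\gamma p)\,d\gamma=1$ for all $p$. Then $\int_\Gamma(V\chi)(\gamma p)\,d\gamma=0$. Since $d\gamma$ is invariant under inversion,
\begin{align*}
-\int\chi\,\mathrm{div}_\nu V\ \nu
&=\int_\Gamma\int\chi(\gamma p)\,(V\chi)(p)\,\nu(p)\,d\gamma\\
&=\int\chi(p)\int_\Gamma(V\chi)(\gamma^{-1}p)\,d\gamma\ \nu(p)=0.\qedhere
\end{align*}
\end{proof}

\begin{lemma}\label{expanding}
Suppose that $B$ is hyperbolic and $k>0$. Then $\mathcal D$ carries a density $\nu$ and a vector field $V$, both invariant under all translations and linear automorphisms, with $\mathrm{div}_\nu V=k+m>0$.
\end{lemma}
\begin{proof}
Since $\Aut(B)$ acts properly, it preserves a density $\nu_B$. Put $\xi(y)=-d\log\kappa(y)\in C^*$. By \eqref{positive}, $\xi(y)\circ\sigma$ is a symplectic form on $W$. The density
$$
\nu=\kappa(y)^2\ \nu_B\ |(\xi(y)\circ\sigma)^m|\ dx\,dy
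$$
is invariant, and $y\mapsto\lambda y$ multiplies it by $\lambda^{-k-m}$. Take $V=-\sum y_a\,\partial/\partial y_a$.
\end{proof}

\section{Complete holomorphic vector fields}\label{fields}
In Sections~\ref{fields}--\ref{proof1}, $M$ and $G$ are as in Theorem~\ref{main1}, and $M=GM_0$ with $M_0$ compact. We refer to \cite{Kob} for the basic theory of hyperbolic manifolds. The group $G$ is a Lie group acting properly, so it preserves a Hermitian metric $|\cdot|$. By cocompactness this metric is complete and uniformly equivalent to the Kobayashi--Royden metric. In particular, closed balls for the Kobayashi distance $d$ are compact, and $M$ is taut.

We identify the Lie algebra $\g$ with an algebra of complete real holomorphic vector fields, with the bracket of vector fields. Thus $\Ad(g)X=g_*X$. We write $e^{sV}$ for the flow of a vector field $V$, and $J$ for the complex structure. Positive constants $c$ may change from line to line.

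\subsection{The imaginary lifetime}
For $X\in\g$, let $T_X(p)\in(0,\infty]$ be the maximal forward existence time of the flow of $JX$ from $p$. The map
$$
\tau=a+\sqrt{-1}s\ \longmapsto\ e^{\tau X}p:=e^{aX}e^{sJX}p
$$
is holomorphic on the strip $-T_{-X}(p)<s<T_X(p)$. Hence
\begin{equation}\label{schwarz}
|X(p)|\le\frac{c}{\min\{T_X(p),T_{-X}(p)\}}.
\end{equation}
In particular, $X(p)=0$ if both times are infinite.

\begin{lemma}\label{lifetime}
\begin{enumerate}
\item $T_X(p)$ is a continuous function of $(X,p)$ with values in $(0,\infty]$.
\item For each $X$, the function $T_X$ is plurisuperharmonic or identically infinite.
\item Let $\mathfrak b\subset\g$ be an abelian subalgebra. Then $D_p=\{Y\in\mathfrak b:T_Y(p)>1\}$ is open and convex, and $D_{e^{JY}p}=D_p-Y$ for $Y\in D_p$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Lower semicontinuity holds for every ordinary differential equation. Suppose that $(X_j,p_j)\to(X,p)$ and $T_{X_j}(p_j)\ge t$. For some $\epsilon>0$, the maps $e^{\tau X_j}p_j$ on $-\epsilon<\IM\tau<t$ have a convergent subsequence, by tautness. The limit is an integral curve of $X$ through $p$. Thus $T_X(p)\ge t$.

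(2) Let $f$ be a holomorphic map into $M$ from a neighborhood of the closed unit disc $\overline\Delta$. Let $h$ be a polynomial with $0<\IM h<T_X\circ f$ on $\partial\Delta$. It suffices to prove the same inequality in $\Delta$. Let $s_*$ be the supremum of those $s\in[0,1]$ for which $s\,\IM h<T_X\circ f$ on $\overline\Delta$. For $s<s_*$ we have holomorphic discs
$$
f_s(\zeta)=e^{sh(\zeta)X}f(\zeta).
$$
At an interior point close enough to $\partial\Delta$, their values stay in a compact set as $s\to s_*$. Since holomorphic maps do not increase the Kobayashi distance, this is true at every $\zeta\in\Delta$. The corresponding trajectories can therefore be continued, so $s_*\IM h<T_X\circ f$ on $\overline\Delta$. It follows that $s_*=1$.

(3) Let $Y_1,Y_2\in D_p$. The function $T_{Y_1}(e^{\tau Y_2}p)$ does not depend on $\RE\tau$. By (2), it is a positive concave function of $\IM\tau$, or is identically infinite. Hence $T_{Y_1}(e^{sJY_2}p)>1-s$ for $0\le s\le1$. So $e^{s_1JY_1}e^{s_2JY_2}p$ is defined for $s_1,s_2\ge0$ with $s_1+s_2\le1$. Since the fields commute, this map sends rays from the origin to integral curves. This proves convexity.

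The map $Y\mapsto e^{JY}p$ now sends every segment in $D_p$ to an integral curve. This gives $D_p-Y\subset D_{e^{JY}p}$, and the reverse inclusion follows by symmetry.
\end{proof}

\subsection{The nilradical}
Let $\fn$ be the nilradical of $\g$ and let $N\subset G$ be the corresponding connected subgroup. It is closed and normal. Recall that $\fn=0$ exactly when $\g$ is semisimple, where the zero algebra counts as semisimple.

\begin{lemma}\label{free}
The group $N$ is simply connected and acts freely on $M$.
\end{lemma}
\begin{proof}
A connected nilpotent Lie group has a unique maximal compact subgroup, which is a torus. Since isotropy groups are compact, it suffices to show that the Lie algebra $\mathfrak t$ of this torus is zero. Suppose otherwise, and apply Lemma~\ref{lifetime}(3) to $\mathfrak t$.

The torus is normal in $G$, so $\Ad(G)$ preserves Lebesgue measure on $\mathfrak t$. For $q\in M_0$, the sets $D_q$ contain a fixed ball about $0$. Since $D_{gq}=\Ad(g)D_q$, every $D_p$ contains an ellipsoid of a fixed volume $v_0>0$ centered at $0$. By Lemma~\ref{lifetime}(3), it contains such an ellipsoid centered at each of its points.

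A torus has only countably many subtori, so we can choose $p$ at which no nonzero element of $\mathfrak t$ vanishes. By \eqref{schwarz}, the convex set $D_p$ contains no line. Hence some nonzero linear function $\xi$ is proper and bounded below on $\overline{D_p}$. Let $\mu$ be its minimum. An ellipsoid in $D_p$ whose center satisfies $\xi<\mu+\epsilon$ lies in $D_p\cap\{\xi<\mu+2\epsilon\}$. The volume of this set tends to zero with $\epsilon$, a contradiction.
\end{proof}

Thus $X\mapsto|X(p)|$ is a norm on $\fn$ for every $p$. By cocompactness,
\begin{equation}\label{harnack}
|\nabla(JX)|\le c|X|\quad\text{on }M,\text{ for all }X\in\fn,
\end{equation}
where $\nabla$ is the Levi-Civita connection. In particular $\log|X|$ is uniformly Lipschitz for $X\ne0$. Define
$$
\overline C=\{X\in\fn:\ T_X\equiv\infty\},\qquad \fa=\mathrm{span}\,\overline C .
$$

\begin{lemma}\label{cone}
\begin{enumerate}
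\item If $X\in\fn$ and $T_X(p)=\infty$ at one point $p$, then $X\in\overline C$.
\item If $\fn\ne0$, then $\fa\ne0$.
\item $\overline C$ is a closed convex $\Ad(G)$-invariant cone containing no line, and $\fa$ is abelian.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) Put $p_s=e^{sJX}p$. By \eqref{schwarz}, $|X(p_s)|\le c/(1+s)$ for $s\ge0$. By \eqref{harnack}, there is $c_1>0$ such that $|\nabla(JX)|\le c_1/(1+s)$ on the Riemannian unit ball about $p_s$. Let $q$ be at small Riemannian distance $\delta$ from $p$. By Gronwall's inequality, $e^{sJX}q$ exists and stays within $\delta(1+s)^{c_1}$ of $p_s$ as long as this number is less than one. Therefore
$$
T_X(q)\ge\delta^{-1/c_1}-1.
$$
The means of a superharmonic function over circles of radius $r$ grow at most like $\log(1/r)$ as $r\to0$. So $T_X$ is identically infinite on every small holomorphic disc through $p$. Lemma~\ref{lifetime}(2) then gives $T_X\equiv\infty$.

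(2) Take $0\ne X\in\fn$ and $p\in M$. By \eqref{schwarz}, we may assume that $T_X(p)<\infty$ after changing the sign of $X$. By completeness there are $s_j\to T_X(p)$ with $\lambda_j=|X(p_{s_j})|\to\infty$. Choose $g_j\in G$ such that, along a subsequence, $g_jp_{s_j}\to q$. The fields $X_j=-\Ad(g_j)X/\lambda_j$ have length one at these points, so a subsequence converges to a nonzero $X_\infty\in\fn$. Since $T_{X_j}(g_jp_{s_j})\ge s_j\lambda_j$, we have $T_{X_\infty}(q)=\infty$. Now apply (1).

(3) Closedness follows from Lemma~\ref{lifetime}(1), invariance is clear, and $\overline C\cap(-\overline C)=0$ by \eqref{schwarz}. Let $X,Y\in\overline C$ and $s>0$. The holomorphic self-map $f_r=e^{sJX/r}\circ e^{sJY/r}$ satisfies
$$
d(f_r^{j+1}p,f_r^jp)\le d(f_rp,p)=O(1/r).
$$
Thus the points $f_r^jp$ with $0\le j\le r$ stay in a fixed compact set. As $r\to\infty$, they converge to an integral curve of $J(X+Y)$ on $[0,s]$. Hence $X+Y\in\overline C$.

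Finally, $\fa$ is a nilpotent ideal. If it is not abelian, take $Y$ in its second center but not in its center, and $X\in\overline C$ with $[Y,X]\ne0$. Then $\Ad(e^{tY})X=X-t[Y,X]$ is a line in $\overline C$, which is impossible.
\end{proof}

\subsection{The cone coordinate}
Assume that $\fa\ne0$, and let $C$ be the interior of $\overline C$ in $\fa$. From now on $D_p$ refers to the subalgebra $\fa$. We write $Y\le Y'$ if $Y'-Y\in\overline C$.

\begin{proposition}\label{vertex}
There is a continuous map $y\colon M\to C$ with $D_p=C-y(p)$. It satisfies
\begin{equation}\label{yequiv}
y(gp)=\Ad(g)y(p),\qquad y(e^{JY}p)=y(p)+Y\qquad(g\in G,\ Y\in D_p).
\end{equation}
Moreover, $\xi\circ y$ is plurisuperharmonic for every $\xi\in\overline{C^*}$.
\end{proposition}
\begin{proof}
{\bf Step 1: $D_p$ is a cone.} By Lemma~\ref{cone}(1), the recession cone of $D_p$ is $\overline C$. Fix $\xi\in C^*$, $E\in C$ and a Euclidean norm $\|\cdot\|$ on $\fa$. Then $\xi$ attains its minimum on $\overline{D_p}$ at a point $v$, and $v+C\subset D_p$. Put $q_\lambda=e^{J(v+\lambda E)}p$ for $\lambda>0$. We claim that
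\begin{equation}\label{isotropic}
c^{-1}\|Y\|\le\lambda\,|Y(q_\lambda)|\le c\|Y\|\qquad(Y\in\fa),
\end{equation}
with $c$ independent of $\lambda$. The upper bound follows from \eqref{schwarz}, since $D_{q_\lambda}\supset C-\lambda E$.

For the lower bound, there is $\epsilon>0$ with the following property. For every $q\in M$ there is $E_q\in C$ such that
$$
-E_q\in D_q,\qquad\{Y:|Y(q)|\le\epsilon\}\subset\{Y:-E_q\le Y\le E_q\}.
$$
Indeed, one small vector works for all $q\in M_0$, and we transport it by $G$. Since $\xi\ge-\lambda\xi(E)$ on $D_{q_\lambda}$, we get $\xi(E_{q_\lambda})\le\lambda\xi(E)$. As $\xi\in C^*$, the order interval above has diameter $O(\lambda)$ at $q=q_\lambda$. This proves \eqref{isotropic}.

Choose $\lambda_j\to0$ and $g_j\in G$ with $g_jq_{\lambda_j}\to q$. By \eqref{isotropic}, the maps $\ell_j=\lambda_j\Ad(g_j)|_\fa$ and their inverses are bounded. We may assume that $\ell_j\to\ell\in\Aut(C)$. For $Y\in D_p$ we have $Y-v-\lambda_jE\in D_{q_{\lambda_j}}$, and hence
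$$
T_{\ell_j(Y-v-\lambda_jE)}(g_jq_{\lambda_j})>1/\lambda_j.
$$
In the limit $T_{\ell(Y-v)}(q)=\infty$, so $Y-v\in\overline C$. Thus $D_p=v+C$. Put $y(p)=-v$, which lies in $C$ because $0\in D_p$.

{\bf Step 2: properties of $y$.} The identities \eqref{yequiv} follow from the corresponding identities for $D_p$. Let $p_j\to p$. If $y(p_j)$ were unbounded, a limit direction $E'\in\overline C\setminus\{0\}$ would satisfy $T_{-E'}(p)=\infty$, which is impossible. By Lemma~\ref{lifetime}(1), every limit $y_*$ of $y(p_j)$ satisfies $D_p=C-y_*$. So $y$ is continuous.

The function $\phi(Y)=\sup\{s:Y-sE\in C\}$ is finite, concave and homogeneous on $\fa$. It satisfies $\phi(Y+sE)=\phi(Y)+s$ and $\overline C=\{\phi\ge0\}$. For $Y\in C$ and $t>0$, the function
$$
p\longmapsto\phi(tY+y(p))=T_{-E}(e^{tJY}p)
$$
is plurisuperharmonic. If $\phi$ is differentiable at $Y$, we subtract $t\phi(Y)$ and let $t\to\infty$. This shows that $d\phi_Y\circ y$ is plurisuperharmonic. The function $\phi$ is the infimum of these linear forms $d\phi_Y$, so the closed convex cone they generate is $\overline{C^*}$.
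\end{proof}

\section{The Siegel fibration}\label{fibration}
We now prove the first part of Theorem~\ref{main1}, in the following more precise form.

\begin{proposition}\label{fib}
The manifold $M$ is a Siegel domain of the third kind over a hyperbolic manifold $B$, with the cone $C\subset\fa$ of Section~\ref{fields}. We have $G=U\rtimes L$, where $U$ is the group of all translations and $L$ consists of linear automorphisms. The Lie algebra $\fu$ of $U$ satisfies $\fa\subset\fu\subset\fn$, and $\Ad(g_j)|_\fu\to0$ for some sequence $g_j\in G$.
\end{proposition}

If $\fa=0$ we take $B=M$. So assume that $\fa\ne0$.

\subsection{The dilation flow and its limit retraction}
For $t\in\R$ define
$$
\Lambda_tp=e^{(e^t-1)Jy(p)}p,
$$
where $y(p)$ is regarded as a fixed element of $\fa$. By Proposition~\ref{vertex}, this is a continuous flow that commutes with $G$, and $y\circ\Lambda_t=e^ty$.

\begin{lemma}\label{equi}
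There is a finite nondecreasing function $\Theta$ with $\Theta(0+)=0$ such that $d(\Lambda_tp,\Lambda_tq)\le\Theta(d(p,q))$ for all $t\ge0$.
\end{lemma}
\begin{proof}
Let $\delta\ge0$ be minimal with $e^{-\delta}y(p)\le y(q)\le e^\delta y(p)$. By continuity, equivariance and cocompactness, $\delta$ is bounded by a function of $d(p,q)$ that tends to zero with $d(p,q)$.

Put $Y=(e^t-1)y(p)\in\overline C$. Since $e^{JY}$ is a holomorphic self-map of $M$, we have $d(\Lambda_tp,e^{JY}q)\le d(p,q)$. Let $y_1,y_2$ be the values of $y$ at $e^{JY}q$ and $\Lambda_tq$. They satisfy $e^{-\delta}y_1\le y_2\le e^\delta y_1$. The flow of $J(y_2-y_1)$ joins these two points in time one, and $\pm(y_2-y_1)\le(e^\delta-1)y$ along the way. By \eqref{schwarz}, this path has length at most $c(e^\delta-1)$.
\end{proof}

The flow descends to the compact space $M/G$, where it has a recurrent point. Let $p_0\in M$ lie over this point and put $y_0=y(p_0)$. Consider the maps that fix $p_0$ and are locally uniform limits of sequences $g_j\Lambda_{t_j}$, with $g_j\in G$ and $t_j\to\infty$. By Lemma~\ref{equi} and the Arzel\`a--Ascoli theorem, they form a nonempty compact set. It is closed under composition, because $\Lambda$ commutes with $G$. Every compact topological semigroup has an idempotent, so we can fix
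\begin{equation}\label{Pi}
\Pi=\lim g_j\Lambda_{t_j},\qquad t_j\to\infty,\qquad\Pi^2=\Pi,\qquad\Pi p_0=p_0 .
\end{equation}
The maps $e^{t_j}\Ad(g_j)|_\fa\in\Aut(C)$ converge, since their values at $y(p)$ tend to $y(\Pi p)$. The limit fixes $y_0$, so it lies in $\Aut(C)$ by properness. It is also idempotent. Therefore
\begin{equation}\label{scalar}
e^{t_j}\Ad(g_j)|_\fa\to\mathrm{id},\qquad y\circ\Pi=y .
\end{equation}

Although $\Pi$ is not holomorphic, it determines a holomorphic map. By \eqref{Pi} and \eqref{scalar}, the holomorphic self-maps $e^{Jy_0}\circ g_j$ converge locally uniformly to
$$
\pi(p)=e^{J(y_0-y(p))}\,\Pi p .
$$
Since $\Ad(g_j)|_\fa\to0$, we have $\pi(e^{JY}p)=\pi(p)$ for $Y\in D_p$. Also $\pi\circ\Pi=\pi$, and consequently $\pi^2=\pi$. The image of a holomorphic retraction is a closed complex submanifold \cite{Ab}. Hence $B=\pi(M)$ is a connected hyperbolic manifold, and $y\equiv y_0$ on $B$.

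The map $(b,y)\mapsto e^{J(y-y_0)}b$ on $B\times C$ is an immersion with continuous left inverse $(\pi,y)$. We use it to identify
$$
\Sigma:=\Pi(M)=B\times C,
$$
a closed real submanifold of $M$. Each slice $B\times\{y\}$ is a complex submanifold.

\begin{lemma}\label{sweep}
We have $M=G\Sigma$.
\end{lemma}
\begin{proof}
Since $d(\Pi p,\Pi q)=\lim d(\Lambda_{t_j}p,\Lambda_{t_j}q)$, the relation $\Pi p=\Pi q$ is invariant under $G$. It is also invariant under $\Lambda$, which commutes with $\Pi$. Cocompactness and the local uniformity in \eqref{Pi} give, for each $r$,
\begin{equation}\label{contract}
\sup\{d(\Lambda_{t_j}p,\Lambda_{t_j}q):\ \Pi p=\Pi q,\ d(p,q)\le r\}\longrightarrow0 .
\end{equation}
We claim that
\begin{equation}\label{backward}
\Sigma=\Big\{p:\ \sup_{s\ge0}d(\Lambda_{-s}p,\Lambda_{-s}p_0)<\infty\Big\}.
\end{equation}
If $p\in\Sigma$, then $\Lambda_{-s}p=\lim g_j\Lambda_{t_j-s}p$, and likewise for $p_0$. So the supremum is at most $\Theta(d(p,p_0))$. Conversely, suppose that the supremum is finite for $p$. Then the pairs $(\Lambda_{-t_j}p,\Lambda_{-t_j}\Pi p)$ are at bounded distance. Applying \eqref{contract} to them gives $p=\Pi p$.

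Now let $p$ be arbitrary, and let $r$ be the diameter of $M_0$. For $t>0$, choose $h_t\in G$ with $d(h_t\Lambda_{-t}p,\Lambda_{-t}p_0)\le r$. By Lemma~\ref{equi},
$$
d(\Lambda_{-s}h_tp,\Lambda_{-s}p_0)\le\Theta(r)\qquad(0\le s\le t).
$$
The case $s=0$ shows that the $h_t$ lie in a compact subset of $G$. By \eqref{backward}, any limit $h$ as $t\to\infty$ satisfies $hp\in\Sigma$.
\end{proof}

\subsection{The contracted subgroup}
\begin{lemma}\label{product}
There is a closed connected normal subgroup $U\subset N$ of $G$, with Lie algebra $\fu\supset\fa$, such that $\Ad(g_j)|_\fu\to0$ and the action map $U\times\Sigma\to M$ is a diffeomorphism. The maps $y$ and $\pi$ are $U$-invariant, and $U$ centralizes $\fa$. In particular, $y$ is smooth.
\end{lemma}
\begin{proof}
{\bf Step 1: $\Ad(g_j)$ is bounded.} Otherwise, along a subsequence, there are $X\in\g$ and $\lambda_j\to\infty$ with $X_j=\Ad(g_j)X/\lambda_j\to X_\infty\ne0$. Passing to the limit in
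$$
e^{sX_j}g_j\Lambda_{t_j}p_0=g_j\Lambda_{t_j}e^{sX/\lambda_j}p_0
$$
shows that $X_\infty(p_0)=0$. The isotropy group is compact, so $\ad X_\infty$ is semisimple. Its eigenvalues are the limits of those of $\ad X/\lambda_j$, so they vanish. Hence $X_\infty$ is central in $\g$ and lies in $\fn$. This contradicts Lemma~\ref{free}.

{\bf Step 2: a splitting of $\g$.} Pass to a subsequence with $\Ad(g_j)\to P$, and put $\fu=\ker P$. It contains $\fa$ by \eqref{scalar}. For $h\in G$, the element $g_jhg_j^{-1}$ sends $g_j\Lambda_{t_j}p_0$ to $g_j\Lambda_{t_j}hp_0$. Both sequences converge, so these elements are bounded in $G$. It follows that $\fu$ is $\Ad(G)$-invariant. Each $X\in\fu$ has conjugates tending to zero, so $\ad X$ is nilpotent. By Engel's theorem, $\fu\subset\fn$. By Lemma~\ref{free}, $U=\exp\fu$ is closed and acts freely.

From \eqref{Pi} we obtain
$$
\Pi\circ e^{X}=e^{PX}\circ\Pi\qquad(X\in\g).
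$$
So $\Pi$ is $U$-invariant, and the fields in $P\g$ are tangent to $\Sigma$. In particular $y$ and $\pi$ are $U$-invariant, and $U$ centralizes $\fa$ by \eqref{yequiv}. If $X\in\fu\cap P\g$, then $e^{sX}p_0=\Pi e^{sX}p_0=p_0$, so $X=0$. Therefore $\g=\fu\oplus P\g$.

{\bf Step 3: the action map $\Phi\colon U\times\Sigma\to M$.} It is injective, because $\Pi(up)=p$ for $p\in\Sigma$ and $U$ acts freely.

To see that it is an immersion, suppose that $X\in\fu$ is tangent to $\Sigma$ at $p$. Applying $d\pi$ shows that $X(p)=JY(p)$ for some $Y\in\fa$. The fields $X$ and $JY$ commute, so their trajectories from $p$ coincide. Comparing the values of $y$ gives $Y=0$, and then $X=0$.

By Lemma~\ref{sweep} and Sard's theorem, the map $G\times\Sigma\to M$ is a submersion at some point. So for some $p\in\Sigma$,
$$
T_pM=\g(p)+T_p\Sigma=\fu(p)+T_p\Sigma .
$$
Hence $\dim U+\dim\Sigma=\dim M$, and $\Phi$ is an open embedding.

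Finally, let $p\in M$ and $q=\Pi p$. Both $g_j\Lambda_{t_j}p$ and $g_j\Lambda_{t_j}q$ tend to $q\in\Sigma$, so they eventually lie in the open set $U\Sigma$. They have the same image under $\Pi$, and therefore lie in the same $U$-orbit. Since $U$ is normal and commutes with $\Lambda$, we conclude that $p\in Uq$.
\end{proof}

\subsection{The complex structure}
\begin{proof}[Proof of Proposition~\ref{fib}]
Define $\fa$-valued forms on $M$ by
$$
\theta=dy\circ J,\qquad\sigma=d\theta=-2\sqrt{-1}\,\partial\bar\partial y .
$$
They are $G$-equivariant, and they are invariant under $U$ and under the local maps $e^{JY}$ with $Y\in\fa$. The form $\theta+\sqrt{-1}dy$ has type $(1,0)$. We have $\theta(Y)=Y$ for $Y\in\fa$, and $\theta$ vanishes on $T\Sigma$.

By Proposition~\ref{vertex}, $\sigma(v,Jv)\in\overline C$ for every tangent vector $v$. By the Cauchy--Schwarz inequality, $\sigma(v,Jv)=0$ then implies $v\in\ker\sigma$. In particular the slices $B\times\{y\}$ are tangent to $\ker\sigma$. Cartan's formula gives $\iota_Y\sigma=0$ for $Y\in\fa$, and hence $\iota_{JY}\sigma=0$. Thus
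\begin{equation}\label{kernel}
T_p\Sigma\oplus\fa(p)\subset\ker\sigma_p\qquad(p\in\Sigma).
\end{equation}

{\bf Step 1: the space $W$.} For $X\in\fu$ we have $d(\theta(X))=-\iota_X\sigma$. By \eqref{kernel}, $\theta(X)$ is constant on $\Sigma$. Its value defines a projection $\mathrm{pr}\colon\fu\to\fa$, and we let $W$ be its kernel. The invariance of $\theta$ also gives
\begin{equation}\label{bracket}
\sigma(X,X')=\mathrm{pr}[X,X']\quad\text{on }\Sigma\qquad(X,X'\in\fu).
\end{equation}
At $p=(b,y)\in\Sigma$, the space $W(p)=\ker d\pi\cap\ker dy\cap\ker\theta$ is $J$-invariant. This defines a complex structure $J_b$ on $W$. It is independent of $y$, because the maps $e^{JY}$ are holomorphic and commute with $U$. The elements of $W$ are holomorphic vector fields, so evaluation is a holomorphic bundle map from $B\times W_\CC$ onto $(\ker d\pi/\fa_\CC)|_B$. Its kernel is the $(-\sqrt{-1})$-eigenspace of $J_b$, which therefore depends holomorphically on $b$.

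{\bf Step 2: $\sigma$ is nondegenerate on $W$.} Let
$$
W_0=\{X\in W:\mathrm{pr}[X,\fu]=0\}.
$$
By the Jacobi identity it is a subalgebra. By \eqref{kernel} and \eqref{bracket}, the space $W_0(p_0)=W(p_0)\cap\ker\sigma$ is $J$-invariant. Hence the closed orbit $\exp(W_0)p_0$ is a complex submanifold. If $W_0\ne0$, take a nonzero $X$ in the center of this nilpotent algebra. Then $X$ has constant length on the orbit, so $JX$ is complete there. This contradicts \eqref{schwarz} and Lemma~\ref{free}. Thus $W_0=0$, and \eqref{positive} holds.

{\bf Step 3: $[\fu,\fu]\subset\fa$.} Fix $\xi\in C^*$ and put $\|X\|_p^2=\xi(\sigma_p(X,JX))$. These are seminorms on $\fu/\fa$ which depend continuously on $p$ and are unchanged by $\Lambda_t$. By Step 2, $\|\cdot\|_{p_0}$ is a norm. At $p_j=g_j\Lambda_{t_j}p_0$, equivariance gives
$$
\|\Ad(g_j)X\|^2_{p_j}=\xi\big(\Ad(g_j)\,\sigma_{p_0}(X,JX)\big).
$$
Since $p_j\to p_0$, it follows from \eqref{scalar} that $e^{t_j/2}\|\Ad(g_j)X\|_{p_0}\to\|X\|_{p_0}$. As $\Ad(g_j)$ preserves brackets,
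$$
\|[X,X']\|_{p_0}=\lim e^{t_j/2}\,\big\|[\Ad(g_j)X,\Ad(g_j)X']\big\|_{p_0}\le\lim c\,e^{-t_j/2}=0 .
$$
Hence $[u,v]=\sigma(u,v)$ for $u,v\in W$.

{\bf Step 4: coordinates.} By Lemma~\ref{product}, the map
$$
(b,u,x,y)\longmapsto e^{u+x}\,e^{J(y-y_0)}\,b
$$
is a diffeomorphism from $B\times W\times\fa\times C$ onto $M$. With our convention for the bracket,
$$
e^{u+sv}=e^u\,e^{sv+\frac s2\sigma(u,v)}\qquad(u,v\in W).
$$
So the coordinate vector in the direction $v\in W$ is the $U$-translate of the value of $v+\frac12\sigma(u,v)$ at $(b,y)\in\Sigma$. It follows that $\theta=dx+\frac12\sigma(u,du)$, and that the $J_b$-linear forms in $du$ have type $(1,0)$. This is the complex structure of Section~\ref{third}, and $U$ acts by its translations.

The group $G$ preserves the distribution $\ker\sigma\cap\ker\theta$, whose leaves are the $U$-translates of $\Sigma$. Hence $G=U\rtimes L$, where $L$ is the stabilizer of $\Sigma$. Each $l\in L$ preserves $W$ and permutes the slices $B\times\{y\}$ holomorphically. Since $l\,e^{JY}=e^{J\Ad(l)Y}l$, it acts by
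$$
(b,u,x,y)\mapsto(l_Bb,\ \Ad(l)u,\ \Ad(l)x,\ \Ad(l)y)
$$
for some $l_B\in\Aut(B)$. This is a linear automorphism.
\end{proof}

\section{Proof of Theorem~\ref{main1}}\label{proof1}
We keep the notation of Proposition~\ref{fib}. The group $L$ acts properly and cocompactly on $\Sigma=B\times C$. Let $H$ be the closure of its image in $\Aut(B)$. This is a closed cocompact subgroup, so the preceding sections also apply to $(B,H)$.

\subsection{Semisimplicity on the base}
\begin{lemma}\label{trivial}
The group $N$ acts trivially on $B$.
\end{lemma}
\begin{proof}
Write $N=U\rtimes N'$ with $N'=N\cap L$, and let $\fn'$ be the Lie algebra of the connected group $N'$. On $\Sigma$, a field $X\in\fn'$ has the form $(X_B(b),X_\fa y)$ with $X_\fa$ linear. Suppose that $X_B(b)\ne0$. As in Lemma~\ref{cone}(2), after changing the sign of $X$ there are points $b_j=e^{s_jJX_B}b$, with $s_j$ increasing to a positive finite limit, at which the Kobayashi length $\lambda_j$ of $X_B$ tends to infinity.

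Choose $l_j\in L$ such that a subsequence of $l_j(b_j,y_0)$ converges to $(b_\infty,y_\infty)\in\Sigma$. Then the maps $\Ad(l_j)|_\fa$ stay in a compact subset of $\Aut(C)$. Put $X_j=-\Ad(l_j)X/\lambda_j\in\fn'$. Its linear part $(X_j)_\fa$ tends to zero, and its $B$-component has Kobayashi length one at $l_jb_j$. By Lemma~\ref{free}, a subsequence converges to a nonzero $X_\infty\in\fn'$ with $(X_\infty)_\fa=0$.

By Lemma~\ref{lifetime}(1) on $B$, the flow of $J(X_\infty)_B$ from $b_\infty$ exists for all positive times. Since $X_\infty$ is tangent to the complex submanifold $B\times\{y_\infty\}$, we get $T_{X_\infty}(b_\infty,y_\infty)=\infty$. Lemma~\ref{cone}(1) gives $X_\infty\in\fa\subset\fu$. This contradicts $\fu\cap\fn'=0$.
\end{proof}

It follows that $N'$ acts freely and properly on $C$, and that
$$
M/N=B\times\widehat C,\qquad\widehat C=C/N'.
$$
The group $\Gamma=G/N$ acts on this product properly and cocompactly, and on each factor separately. The invariant metric of $C$ induces a $\Gamma$-invariant density $\widehat\nu$ on $\widehat C$.

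The group $\Gamma$ is unimodular. To see this, let $\mathfrak r$ be the radical of $\g$. On $\g/\mathfrak r$, the group $\Ad(G)$ preserves the nondegenerate Killing form. It also permutes the finitely many weights $\alpha$ of $\mathfrak r$ on $\g_\CC$, whose common kernel is $\fn$. So it preserves the positive definite form $\sum|\alpha|^2$ on $\mathfrak r/\fn$. Thus $|\det\Ad(g)|=1$ on $\g/\fn$.

\begin{proposition}\label{semisimple}
The Lie algebra of $H$ is semisimple.
\end{proposition}
\begin{proof}
Suppose not. By Lemma~\ref{cone}(2) and Proposition~\ref{fib} applied to $(B,H)$, the manifold $B$ is itself a Siegel domain of the third kind with a nonzero cone. Lemma~\ref{expanding} gives an $H$-invariant density $\nu$ and an $H$-invariant vector field $V$ on $B$ with positive divergence. Regard $V$ as a vector field on $B\times\widehat C$, with the density $\nu\otimes\widehat\nu$. This contradicts Lemma~\ref{div} for $\Gamma$.
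\end{proof}

\subsection{Splitting of the base}
Let $S$ be the identity component of $H$, with Lie algebra $\mathfrak s$. Let $Z$ be the kernel of $\Ad\colon H\to\Aut(\mathfrak s)$. It is discrete and centralizes $S$. Let $R\subset S$ be the connected solvable subgroup in an Iwasawa decomposition. It is contractible and has no nontrivial compact subgroup. The group
$$
H'=\Ad^{-1}(\Ad R)=RZ
$$
is closed. Since the inner automorphisms have finite index in $\Aut(\mathfrak s)$, the quotient $H/H'$ is compact. Thus $H'$ acts cocompactly on $B$.

Apply Propositions~\ref{fib} and~\ref{semisimple} to $(B,H')$. We obtain a Siegel fibration $\pi'\colon B\to B'$ with a cone $C'$, and a decomposition $H'=U'\rtimes L'$. Here $U'\subset R$, as $U'$ is connected. The closure of the image of $H'$ in $\Aut(B')$ has semisimple Lie algebra. The image of $R$ is a connected solvable subgroup normalized by this closure. Hence $R$ acts trivially on $B'$, and $Z$ acts cocompactly on $B'$.

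\smallskip
{\bf Step 1: $Z$ changes only the $B'$-coordinate.} Write $z\in Z$ as $z=ul$, with $u\in U'$ and $l\in L'$. The map $\Ad(z)$ is the identity on $\fu'=\fa'\oplus W'$. Since $\Ad(u)$ is the identity on $\fa'$ and on $\fu'/\fa'$, while $\Ad(l)$ preserves $W'$, we see that $\Ad(l)$ is the identity on $\fu'$. So $u$ is central in $U'$.

Next, $z$ commutes with $R\cap L'$. By uniqueness of the decomposition, so does $u$. Also $u\in S$ commutes with $Z$. Hence $u$ is central in $H'=U'(R\cap L')Z$. But every element of $U'$ has conjugates tending to the identity. So $u=1$ and $z=l$, which proves the assertion.

\smallskip
{\bf Step 2: $R$ is simply transitive on the fibers.} By Step 1, $R\cap L'$ acts cocompactly on $C'$. Thus $R$ acts cocompactly on each fiber $F$ of $\pi'$. This action is also free and proper. Since $F$ and $R$ are contractible, $F/R$ is a closed contractible manifold. It is therefore a point.

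\smallskip
{\bf Step 3: the fibers are the $S$-orbits.} Consider the holomorphic section $\varsigma(b')=(b',0,0,y')$ of $\pi'$, with $y'\in C'$ fixed. It is $Z$-equivariant by Step 1. For $X\in\mathfrak s$, the holomorphic vector field $d\pi'(X\circ\varsigma)$ on $B'$ is $Z$-invariant. So it is bounded in a complete invariant metric, and it is complete in complex time. Since $B'$ is hyperbolic, it vanishes. Replacing $X$ by $\Ad(r^{-1})X$ with $r\in R$, and using Step 2, we find that $d\pi'(X)=0$ everywhere.

\smallskip
{\bf Step 4: the product decomposition.} Each isotropy group of $S$ is compact and has dimension $\dim S-\dim R$. It is connected, because the fibers are simply connected. These groups are therefore the conjugates of one maximal compact subgroup $K$, and each fiber is the symmetric space $S/K$ of noncompact type. The isotropy representation is a sum of pairwise inequivalent irreducible representations. Hence an invariant complex structure makes $S/K$ a Hermitian symmetric space, and it is determined up to sign on each irreducible factor \cite[Chapter VIII]{Hel}.

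The group $K$ has exactly one fixed point in each fiber. Its fixed set $B^K$ is a complex submanifold, and $\pi'\colon B^K\to B'$ is a holomorphic bijection. Averaging over $K$ shows that it is a submersion, so it is a biholomorphism. The map
$$
S/K\times B^K\to B,\qquad(gK,q)\mapsto gq,
$$
is a diffeomorphism which is holomorphic in $q$. The invariant complex structure that it induces on $S/K$ varies continuously with $q$ in a finite set, so it is constant. With this structure $D=S/K$ is a bounded symmetric domain, and $B\cong D\times B'$.

The group $H$ permutes the $S$-orbits, and it permutes the fixed sets of the conjugates of $K$. So it acts on each factor separately. The discrete group $H/S$ acts properly and cocompactly on $B'=B/S$. Its image in $\Aut(B')$ is therefore discrete, and it equals the image of $L$, which is dense in it. This proves assertion (2) of Theorem~\ref{main1}.

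Assertion (1) is Proposition~\ref{fib}. If $G$ is unimodular, Lemmas~\ref{div} and~\ref{expanding} give $\fa=0$, so $M=B$. \qed

\section{Proofs of Theorem~\ref{main2} and Theorem~\ref{main3}}\label{proof23}

\begin{proof}[Proof of Theorem~\ref{main2}]
A Siegel domain of the second kind is biholomorphic to a bounded domain \cite{PS}. The logarithm of its Bergman kernel is a potential, and it is quasi-invariant under affine automorphisms. So (2) implies (1).

Conversely, let $\varphi$ be as in (1). The forms $\omega=\sqrt{-1}\partial\bar\partial\varphi$ and $d\varphi$ are $G$-invariant. Hence $\omega$ is complete and $\|\partial\varphi\|_\omega$ is bounded. For small $\epsilon>0$,
$$
\sqrt{-1}\partial\bar\partial(-e^{-\epsilon\varphi})=\epsilon e^{-\epsilon\varphi}\big(\omega-\epsilon\sqrt{-1}\,\partial\varphi\wedge\bar\partial\varphi\big)>0 .
$$
A negative subharmonic function on $\CC$ is constant, so $M$ contains no nonconstant entire curve. Brody's reparametrization argument \cite{Kob} applies, since the centers of the discs can be moved into $M_0$ by $G$. It shows that $M$ is hyperbolic. We may replace $G$ by its closure, which still preserves $d\varphi$, and apply Proposition~\ref{fib}.

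Suppose that $\dim B>0$. Restrict $\omega$ and $d\varphi$ to the complex slices $B\times\{y\}$ of $\Sigma$. By Lemma~\ref{trivial} and $N$-invariance, these restrictions descend to the slices of $B\times\widehat C$, and they are $\Gamma$-invariant. Let $V$ be the gradient of $\varphi$ along the slices. Let $\nu$ be the product of the volume forms of the slices with $\widehat\nu$. Then $\mathrm{div}_\nu V$ is the Laplacian of $\varphi$ on the slice. It is positive, because $\varphi$ is strictly plurisubharmonic. This contradicts Lemma~\ref{div}.

So $B$ is a point. Then $M$ is the domain \eqref{second}, on which $G=U\rtimes L$ acts by affine maps.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main3}]
Let $G$ be the group of affine automorphisms of $\Omega$, which is closed in $\Aut(\Omega)$. The potential $\log K_\Omega$ is quasi-invariant under $G$. By the preceding proof, there is a biholomorphism $\Psi\colon\Omega\to\mathcal D\subset\CC^n$ onto a Siegel domain of the second kind. Under $\Psi$, the group $G$ acts affinely and contains the translation group $U$.

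We now have two affine actions of $G$ on $\CC^n$, and hence two representations in $GL(n+1,\CC)$. Each $X\in\fu$ has conjugates tending to zero, so it is nilpotent in both. The two actions of $U$ therefore extend to algebraic actions of the unipotent complex group $U_\CC$ with Lie algebra $\fu_\CC$.

Fix $p\in\Omega$. Since $\fu(p)+J\fu(p)=T_p\Omega$, the orbits of $p$ and of $\Psi(p)$ under the respective actions are open. Orbits of unipotent groups on affine varieties are closed \cite{Ros}, so both actions are transitive on $\CC^n$. The isotropy algebras at $p$ and $\Psi(p)$ coincide, because $\Psi$ is holomorphic and equivariant. Algebraic subgroups of $U_\CC$ are connected, so the isotropy groups coincide too. We obtain an equivariant isomorphism of varieties $\CC^n\to\CC^n$ that sends $p$ to $\Psi(p)$. It agrees with $\Psi$ near $p$, and hence on $\Omega$.

Thus $\Psi$ is a polynomial automorphism, and its Jacobian is constant. The complete K\"ahler--Einstein metric exists by \cite{MY}, since $\mathcal D$ is convex and biholomorphic to a bounded domain. The two canonical potentials of $\Omega$ differ by constants from the pullbacks of those of $\mathcal D$. Lemma~\ref{norm} completes the proof.
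\end{proof}

\begin{remark}\label{notaffine}
The tube $\Omega=\{\RE w_2>(\RE w_1)^2\}$ is affine homogeneous. Indeed, it is preserved by imaginary translations, by weighted dilations, and by the maps
$$
(w_1,w_2)\mapsto(w_1+a,\ w_2+2aw_1+a^2)\qquad(a\in\R).
$$
The polynomial automorphism $(w_1,w_2)\mapsto(w_1,2w_2-w_1^2)$ maps it onto $\mathbb H^2=\{\RE w_2>|w_1|^2\}$. It is not affinely equivalent to $\mathbb H^2$, since $\Omega$ contains a real two-plane and $\mathbb H^2$ does not. The only other two-dimensional Siegel domain, up to linear equivalence, is the product of two half-planes, which is not biholomorphic to the ball.

So polynomial maps are needed in Theorem~\ref{main3}. The same example shows that the affine equivalence stated in Theorem 1.3 of the March 2023 preprint of \cite{LS} has to be replaced by polynomial equivalence.
\end{remark}

\end{document}
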